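\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\asn}{asn}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Affine stratifications of moduli spaces of curves]{Looijenga's affine stratification conjecture holds on a finite cover of the moduli space of curves}
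\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14H10; Secondary 14F17, 14H40, 57K20}
\keywords{Moduli space of curves, mapping class group, affine stratification number, cohomological dimension, compactified Jacobian}

\begin{abstract}
Looijenga conjectured that the moduli space $M_g$ has a stratification by $g-1$ affine varieties. This would explain why the mapping class group has dimension $4g-5$. We prove that a finite cover of $M_g$ has such a stratification, for every $g\geq2$ and over every algebraically closed field. We also prove the corresponding statement, with no cover, for the $n$-th fibre power of the universal curve when $n\geq 2g$. The predicted vanishing theorems for quasi-coherent and constructible sheaves on $M_g$ follow in every characteristic.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Mod_g$ be the mapping class group of a closed orientable surface of genus $g\geq2$. Its virtual cohomological dimension, proper cohomological dimension and proper geometric dimension are all equal to $4g-5$, by work of Harer \cite{Har} and of Aramayona and Mart\'inez-P\'erez \cite{AMP}. For non-orientable surfaces the first of these dimensions was computed by Ivanov \cite{Iv}. Hidber, S\'anchez Salda\~na and Trujillo-Negrete \cite{HST} showed that the three agree for closed non-orientable surfaces of genus other than $4$ and $5$; see \cite{CJLS} for surfaces with punctures. This paper is about the geometry that is expected to lie behind the number $4g-5$.

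The coarse moduli space $M_g$ is the quotient of a classifying space for proper actions of $\Mod_g$, and it is an algebraic variety of dimension $3g-3$. An affine variety has no cohomology above its dimension. So the difference $g-2$ between the two numbers should measure how far $M_g$ is from being affine.

To make this precise, let $X$ be a variety. An \emph{affine flag of length $q$} is a chain of closed subsets
\[X=X_0\supset X_1\supset\dots\supset X_{q+1}=\emptyset\]
in which every $X_i\setminus X_{i+1}$ is affine. The least such $q$ is the \emph{affine stratification number} $\asn X$ of Roth and Vakil \cite{RV}. It is an upper bound for the cohomological dimension of $X$ for quasi-coherent sheaves. Likewise $\dim X+\asn X$ is an upper bound for constructible sheaves. A cover by $q+1$ affine open subsets gives $\asn X\leq q$.

Looijenga conjectured that $\asn M_g=g-2$ (see \cite{RV}), and more strongly that $M_g$ is a union of $g-1$ affine open subsets \cite{FaL}. Either statement contains Harer's upper bound and Diaz's theorem \cite{Di} that complete subvarieties of $M_g$ have dimension at most $g-2$. Both are known for $g\leq5$ \cite{FoL,FoP}. The stratifications used by Diaz and Looijenga \cite{Di,Lo95} have quasi-affine strata, which is not enough. For general $g$, the best upper bound we know is Mondello's theorem \cite{Mo} that the Dolbeault cohomological dimension is at most $2g-2$. Sharp bounds were announced in the preprints \cite{Lo98,Lo12}. The later literature treats the conjecture as open \cite{Mo,FuP,BBP}, and we make no use of those preprints.

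Throughout, $\Bbbk$ is an algebraically closed field of any characteristic. Our main result is the stratification conjecture up to a finite cover.

\begin{theorem}\label{thm:main}
Let $g\geq2$. There is a finite surjective morphism $M'\to M_g$, with $M'$ normal and irreducible, such that
\[\asn M'\leq g-2.\]
For every $m\geq1$, the space $M_{g,m}$ has such a cover with affine stratification number at most $g-1$.
\end{theorem}

We deduce it from a statement in which no cover appears. Let $C_g^n$ be the coarse space of the $n$-th fibre power of the universal curve, so that $C_g^0=M_g$ and $C_g^1=M_{g,1}$. The natural extension of Looijenga's conjecture is $\asn C_g^n=g-2+n$.

\begin{theorem}\label{thm:powers}
Let $g\geq2$, $n\geq2g$ and $a=g-2+n$. There are closed subsets $H_1,\dots,H_a$ of $C_g^n$ with the following properties.
\begin{enumerate}
\item Each $C_g^n\setminus H_i$ is affine, and so is $H_1\cap\dots\cap H_a$.
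\item $H_{g-1}\cap\dots\cap H_a$ is finite over $M_g$, and $H_g\cap\dots\cap H_a$ is finite over $M_{g,1}$.
\end{enumerate}
In particular $\asn C_g^n\leq g-2+n$.
\end{theorem}

In characteristic zero all these bounds are equalities, because the coherent cohomological dimensions of $M_g$ and $M_{g,m}$ are at least $g-2$ and $g-1$ \cite{FuP,BBP}. A finite cover does not affect the cohomological consequences of the conjecture, so we obtain them for $M_g$ itself.

\begin{corollary}\label{cor}
Let $g\geq2$.
\begin{enumerate}
\item $H^i(M_g,\cF)=0$ for every quasi-coherent sheaf $\cF$ and every $i>g-2$.
\item $H^i(M_g,\cF)=0$ for every constructible \'etale sheaf $\cF$ of order invertible in $\Bbbk$ and every $i>\dim\supp\cF+g-2$. Over $\mathbb C$ this also holds for algebraically constructible sheaves in the classical topology.
\end{enumerate}
The same is true for $M_{g,m}$, $m\geq1$, with $g-1$ in place of $g-2$.
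\end{corollary}

We do not prove that $\asn M_g=g-2$, and we do not construct affine open covers. See Section~\ref{sec:questions}.

The proof starts from the obvious fact that $3g-2$ general hypersurfaces cut $M_{g,1}$ down to a finite set. We then add points $y$ to the pointed curve $(C,x)$, one at a time. Each point raises the dimension by one, and we show that it does not raise the number of hypersurfaces needed. The new hypersurfaces depend on $y$ through the point $N(y-x)$ of the Jacobian, for a large $N$. Their intersection is affine because it carries an ample divisor supported at infinity. If $y$ leaves the component of $x$ in a degeneration, the theta class supplies the required poles. If $y$ moves inside that component, it runs into the nodes, and this supplies the required positivity.

Several ingredients have precedents. The relation between the theta class and the cotangent classes underlies the vanishing theorems of \cite{CGJZ}, and is close in spirit to the proof of Diaz's theorem in \cite{GK}. Multiplying by $N$ to make a height small is familiar from Diophantine geometry; see for instance \cite{Hab}. Ampleness on general complete intersections is studied in \cite{Ku}, and the link between affineness and ample divisors at infinity in \cite{Go}. Our filtration of the boundary is the one behind the Kontsevich--Looijenga compactification \cite{Lo95b}.

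Here is the plan. Section~\ref{sec:prelim} sets up the boundary filtration and a notion of positivity, tested on arcs. Section~\ref{sec:useful} proves the general lemmas about this notion. Section~\ref{sec:jac} constructs the compactified Jacobian that we need. Section~\ref{sec:step} contains the induction. The results above are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:questions} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

The assertions of Theorem~\ref{thm:powers} descend from any algebraically closed extension of $\Bbbk$, by spreading out and specializing. So we assume that $\Bbbk$ is uncountable. A \emph{class} is a $\QQ$-line bundle, written additively.

\subsection{The family of curves}
Let $B$ be the normalization of $\overline M_{g,1}$ in a finite normal extension of its function field, with automorphism group $G$. We take the extension so large that $B$ carries a stable pointed curve $(\cC,x)$, and that \'etale locally on $B$ every node has an equation $vw=u^2$. For the second condition, adjoin square roots of finitely many local smoothing parameters. The generic pointed curve has no automorphisms, so $G$ acts on $\cC$.

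Let $B^\circ$ be the locus of smooth curves. For a $B$-scheme $Y$, write $Y^\circ$ for the part over $B^\circ$. Let $Y_n$ be the $n$-th fibre power of $\cC$ over $B$, with $Y_0=B$. The finite morphism $Y_n^\circ/G\to C_g^{n+1}$ is generically radicial and has normal target, so it is a homeomorphism.

Let $\delta$ be the boundary Cartier divisor of $B$, locally the product of the smoothing parameters. Let $\psi$ be the cotangent class at $x$, and let $\Delta\subset\cC$ be the image of $x$. A point $y$ of $\cC$ determines a stable two-pointed curve. The sum of its two cotangent classes is
\[\Psi=(\psi+\Delta)+(\omega_{\cC/B}+\Delta).\]
Cotangent classes are nef \cite[\S4]{Ke}. Hence $\psi$, $\Psi$ and $\Psi-\psi-\Delta$ are nef. The class $\Psi$ is ample relative to $B$ and trivial on $\Delta$.

\subsection{Types}
The \emph{root} of a stable pointed curve is the normalization of the component containing $x$. Its \emph{type} is the pair $(\gamma,\nu)$, where $\gamma$ is its genus and $\nu$ is the number of its points lying over nodes. Order the types lexicographically. Smoothing a node on the root strictly increases the type, and smoothing any other node leaves it unchanged.

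Number the types that occur as $0,1,\dots,\tau$, in increasing order, and let $\gamma_s$ be the genus of type $s$. The last type is $(g,0)$. Let $Z_s\subset B$ be the reduced closed set where the type is less than $s$, and put $S_s=Z_{s+1}\setminus Z_s$. Thus $Z_0=\emptyset$, $Z_{\tau+1}=B$ and $S_\tau=B^\circ$. The root defines a morphism
\[S_s\longrightarrow V_s=M_{\gamma,1+\nu}/\mathfrak S_\nu.\]

\begin{lemma}\label{lem:keel}
The morphism $S_s\to V_s$ is proper, with fibres of dimension at most $3g-2-\gamma_s$. The class $\psi|_{S_s}$ is pulled back from an ample class on $V_s$. Some multiple of $\psi$ has sections on $Z_{s+1}$ whose common zero set is $Z_s$.
\end{lemma}

\begin{proof}
In the stack of stable curves, the locus of type $s$ is a disjoint union of finite quotients of products $\cM_{\gamma,1+\nu}\times\prod_j\overline\cM_{h_j,n_j}$, with $\sum(h_j+n_j-1)\leq g-\gamma$. This gives properness. If there is at least one index $j$, then $\sum(3h_j-3+n_j)\leq3(g-\gamma)-2$. This gives the bound on the fibres.

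By Keel \cite[\S4]{Ke}, $\psi$ is nef on $\overline V_s=\overline M_{\gamma,1+\nu}/\mathfrak S_\nu$ and its exceptional locus lies in the boundary. The exceptional locus of a nef class is its augmented base locus; this is Nakamaye's theorem, valid in every characteristic \cite{Bi}. So $\psi$ is ample on $V_s$, and a multiple of $\psi$ has sections $f$ on $\overline V_s$ whose common zero set is the boundary.

Pull such an $f$ back to $S_s$ and extend it by zero. It becomes regular on a finite cover of $Z_{s+1}$, namely the disjoint union of $Z_s$ and the pull-backs of the compactified products. So locally $\cO[f]$ is a finite $\cO_{Z_{s+1}}$-algebra, equal to $\cO$ away from $Z_s$. As $f$ vanishes over $Z_s$, a power of $f$ lies in the conductor. That power is regular on $Z_{s+1}$.
\end{proof}

\subsection{Heights and arcs}
Let $\Omega$ be an algebraic closure of the function field of $\PP^1$. An $\Omega$-point $p$ of a projective variety comes from a morphism defined on a finite cover of $\PP^1$. The \emph{height} $h_L(p)$ is the degree of the class $L$ on this cover, divided by the degree of the cover. Heights are linear and functorial. We have $h_L(p)\geq0$ if $L$ is nef, or if a multiple of $L$ has a section that does not vanish at $p$. We call $p$ \emph{constant} if it is a $\Bbbk$-point; then all its heights vanish. On a quasi-projective variety we measure heights in a fixed projective embedding. We shall use the following standard fact.

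\begin{enumerate}
\item[(H)] If a constructible subset of $X_1\times X_2$ has finite fibres over $X_1$, there is a constant $C$ such that $h(p_2)\leq C\,h(p_1)$ for all its $\Omega$-points $(p_1,p_2)$.
\end{enumerate}
Indeed, the class pulled back from $X_1$ is big on each component of the closure. This gives the inequality on a dense open set, and Noetherian induction does the rest.

Let $Y$ be a projective $B$-scheme and $W\to Y^\circ$ a finite morphism, with $W$ normal. An \emph{arc} of $W$ is a point $P$ with values in an algebraic closure of $\Omega((\varpi))$. A \emph{model} of $W$ is a normal projective $Y$-scheme that contains $W$ as the dense preimage of $Y^\circ$. An arc has a reduction in every model. The reduction is an $\Omega$-point, and $h_L(P)$ denotes its height. Conversely, every $\Omega$-point of a model is the reduction of an arc.

A \emph{boundary divisor} on $W$ is a $\QQ$-Cartier divisor $D$ on some model, supported outside $W$. It has an order $D(P)$ and a height $h_D(P)$ at each arc, and both are unchanged on passing to a higher model. Inequalities such as $D\leq D'$ refer to orders, and are required at all arcs. Every boundary divisor satisfies $|D|\leq C\delta$ for some $C$. Boundary divisors pull back along $B$-morphisms.

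Every model is dominated by a normalized blow-up of a finite $Y$-scheme, with centre outside $W$. On such a model, if $A$ is ample on $Y$, then $A-F$ is ample for some boundary divisor $F$.

Finitely many boundary divisors $D_i$ have a maximum $D$, obtained by clearing denominators and blowing up the fractional ideal $\sum\cO(D_i)$. The difference $D-D_i$ is effective, so
\begin{equation}\label{eq:max}
D(P)=D_i(P)\quad\Longrightarrow\quad h_D(P)\geq h_{D_i}(P).
\end{equation}
We may replace some of the $D_i$, but not all, by $D_i-m\Delta$ with $m\geq0$, when $Y$ maps to $\cC$. The fractional ideal is still trivial on $W$. So the maximum is still a boundary divisor, and \eqref{eq:max} still holds.

An arc gives a degenerating curve. Its dual graph $\Gamma$ has edge lengths $\ell_e$, the valuations of the smoothing parameters, and $\delta(P)=\sum\ell_e$. If we smooth the nodes of length at most $l$, the type of the resulting curve is a non-decreasing function of $l\geq0$. Let $j_s(P)$ be the least $l$ for which this type is at least $s$, and put $j_{\tau+1}=\infty$. Then
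\[0=j_0\leq j_1\leq\dots\leq j_\tau\leq\delta.\]
Locally on the stack of stable curves, the locus of type less than $s$ is a union of coordinate subspaces. It follows that $j_s$ and the order of the ideal of $Z_s$ are bounded by constant multiples of each other.

Suppose that $j_s<j_{s+1}$. Let $\Gamma_s$ be the component of the root in the subgraph formed by the edges of length at most $j_s$. Gluing the normalized components along the edges of $\Gamma_s$ gives a nodal curve of arithmetic genus $\gamma_s$. Every other edge that meets $\Gamma_s$ has length at least $j_{s+1}$. We call these edges the \emph{exits}.

\subsection{Positive subsets}
Let $\Lambda$ be a product of projective spaces and $W\subset Y^\circ\times\Lambda$ a closed subset. An arc is \emph{vertical} if its reduction in $\Lambda$ is constant. It is \emph{$s$-vertical} if moreover its reduction in $B$ lies in $S_s$ and has constant image in $V_s$. For an $s$-vertical arc we have $j_s=0$ and $h_\psi=0$.

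\begin{definition}
Let $A$ be ample on $Y$. We call $W$ \emph{positive} if there are a finite surjective morphism $W'\to W$ with $W'$ normal, a boundary divisor $D$ on $W'$ and a constant $c>0$, such that $D\geq c\delta$ and $h_D\geq c\,h_A$ for all vertical arcs. We call $W$ \emph{$s$-positive} if the same holds with the height inequality required only for $s$-vertical arcs.
\end{definition}

\section{General lemmas}\label{sec:useful}

In this section $W'$ denotes a cover as in the last definition, and $h_\Lambda$ is the height of a fixed ample class $A_\Lambda$ on $\Lambda$.

\begin{lemma}\label{lem:ample}
Let $W$ be positive (respectively $s$-positive), and let $L$ be a class on a model of $W'$. On a higher model there is a boundary divisor $D'\geq\delta$ such that $D'-L$ is ample on the fibres over $\Lambda$ (respectively on the fibres, over $V_s\times\Lambda$, of the part lying over $S_s$). If $W$ is positive, its fibres over $\Lambda$ are affine.
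\end{lemma}

\begin{proof}
Choose a model carrying $D$, $L$ and a boundary divisor $F$ with $A+A_\Lambda-F$ ample. Choose $m$ so that $m(A+A_\Lambda-F)-L$ is ample. Put $D'=m'D-mF$ with $m'\gg m$, so that $D'\geq\delta$. A curve in one of the fibres in question is the reduction of a vertical (respectively $s$-vertical) arc. On it, the degree of $D'-L$ is at least that of this ample class. So $D'-L$ is nef plus ample on each fibre.

For the last assertion take $L=0$. A fibre of $W'$ is the non-vanishing locus of a section of an ample line bundle, so it is affine. Affineness descends along finite surjective morphisms, by Chevalley's theorem.
\end{proof}

The next result extends the height inequality to arcs along which the root degenerates, provided that it degenerates much more slowly than the exits.

\begin{proposition}\label{prop:extend}
Let $L$ be a class on a model of $W'$. There are constants $C,m,M$ for which the following hold.
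\begin{enumerate}
\item If $W$ is positive, there is a boundary divisor $T\geq\delta$ on $W'$ with $h_T+m\,h_\Lambda\geq h_L$ for all arcs.
\item If $W$ is $s$-positive, there is a boundary divisor $T\geq\delta-Cj_s$ on $W'$ with
\[h_T+m\,h_\psi+m\,h_\Lambda\geq h_L\qquad\text{whenever }j_{s+1}>Mj_s.\]
\item There is a boundary divisor $F_s$ on $B^\circ$ with $j_s\leq F_s\leq Cj_s$, such that $h_{F_s}\leq m\,h_\psi$ whenever $j_{s+1}>Mj_s$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $D'$ and the model $\overline W$ from Lemma~\ref{lem:ample}. In (1) the class $D'-L+mA_\Lambda$ is ample for large $m$, and we put $T=D'$.

For (2), let $Z'\subset\overline W$ be the reduced preimage of $Z_{s+1}$, with ideal $I$. By Lemmas~\ref{lem:keel} and~\ref{lem:ample}, the class $L'=D'-L+m\psi+mA_\Lambda$ is ample on the part of $Z'$ over $S_s$ when $m$ is large. So a multiple of it is generated there by finitely many sections. Multiply these by high powers of the sections from Lemma~\ref{lem:keel}. After increasing $m$, we obtain sections of some $kL'$ on all of $Z'$ whose base ideal $\mathfrak b$ is cosupported over $Z_s$.

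Let $\tilde{\mathfrak b}\subset\cO_{\overline W}$ be the preimage of $\mathfrak b$, and let $kF$ be the exceptional divisor of its blow-up. Then $0\leq F\leq Cj_s$. The class $k(L'-F)$ is globally generated on the closed subscheme
\[\mathrm{Bl}_{\mathfrak b}Z'\subset\mathrm{Bl}_{\tilde{\mathfrak b}}\overline W.\]
This subscheme is cut out by the graded ideal $\bigoplus_l(\tilde{\mathfrak b}^{\,l}\cap I)$, which is generated in degrees at most some $l_0$. Hence it contains the reduction of every arc along which the order of $I$ exceeds $l_0$ times the order of $\tilde{\mathfrak b}$. This condition holds when $j_{s+1}>Mj_s$, for a suitable $M$. For such arcs $h_{L'-F}\geq0$, and we put $T=D'-F$.

For (3), apply the same construction on $B$ to the sections from Lemma~\ref{lem:keel}. The base ideal now has cosupport exactly $Z_s$, so $F$ is comparable to $j_s$. Let $F_s$ be a multiple of $F$.
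\end{proof}

\begin{lemma}\label{lem:general}
Let $Q$ be an embedded projective variety, let $r'\geq\dim Q$, and let $\Sigma$ be a variety parametrizing hypersurfaces of $\PP^{r'}$. Consider a constructible family, with at most $d$ parameters, of irreducible subvarieties of $Q\times\Sigma$, each with non-constant projection to $Q$. Then $r'+1$ general forms of degree $d\geq1$ define a finite morphism $\vartheta\colon Q\to\PP^{r'}$ such that no member of the family lies in $\{(z,\phi):\vartheta(z)\in\phi\}$.
\end{lemma}

\begin{proof}
General forms have no common zero on $Q$, so they define a finite morphism. On a given member choose $d+1$ points with distinct images in $Q$. The values of the forms at these images can be prescribed freely. So the tuples of forms that fail for this member have codimension at least $d+1$.
\end{proof}

Note that $d$ does not depend on the degree of the hypersurfaces in $\Sigma$.

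\section{A compactified Jacobian}\label{sec:jac}

For an arc of $\cC^\circ$, we also write $x$ and $y$ for the points of $\Gamma$ to which the two sections retract. Thus $x$ is the root vertex. Let $R$ be the effective resistance between $x$ and $y$, where each edge has resistance equal to its length. The number of edges is bounded, so there is $c_0>0$, depending only on $g$, with
\begin{equation}\label{eq:res}
c_0\dist(x,y)\leq R\leq\dist(x,y).
\end{equation}

We need a compactification of the Jacobian in which a line bundle near the origin has no gluing parameters at the long edges. We obtain it from the compactification in degree $g-1$ by moving the origin.

\begin{proposition}\label{prop:jac}
There is a projective $B$-scheme $\bP$ with an action of $G$, such that $\bP^\circ$ is the Jacobian of $\cC^\circ$. It carries a relatively ample invariant class $\theta$ with the following property. For $N\geq1$ let $\sigma_N\colon\cC^\circ\to\bP^\circ$ be the map $y\mapsto\cO(N(y-x))$. There is a boundary divisor $E_N$ on $\cC^\circ$ such that, for all arcs,
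\begin{equation}\label{eq:theta}
h_\theta(\sigma_N(P))=N^2h_\Psi(P)-h_{E_N}(P),\qquad N^2R\leq E_N\leq N^2R+\delta.
\end{equation}
Moreover $E_N(P)=0$ if $R(P)=0$.
\end{proposition}

\begin{proof}
\textbf{Local construction.} Blow up the ideal that is $(v,w,u)$ at each node $vw=u^2$. This gives a nodal curve $\tilde\cC\to B$ in which every node is replaced by a rational curve. Let $\cO(\beta)$ be the resulting invertible ideal.

On each member $U$ of a finite \'etale open cover of $B$, choose a line bundle $\cN$ on $\tilde\cC$ with the following degrees: $1$ on the new rational curves, and $g_v-1$ on each old component of geometric genus $g_v$. Such a bundle exists near any point, and the condition on degrees is preserved when nodes are smoothed. The bundle $\cN'=\omega\otimes\cN^{-2}\otimes\cO(\beta)$ has degree zero on every component, so it comes from $\cC$.

Let $\overline J_U$ be the relative moduli space of semistable torsion-free sheaves of rank one and Euler characteristic zero on $\cC_U$ \cite{Si,La,Al}. Semistable means that every torsion-free quotient has $\chi\geq0$. Line bundles of multidegree zero act on $\overline J_U$. If $\Det$ denotes the determinant of cohomology, then $-\Det\cF$ descends to a relatively ample class \cite[\S5]{Al}. The map $L\mapsto L\otimes\cN$ embeds the Jacobian over $U^\circ$ in $\overline J_U$. Let $\bP_U$ be the normalization of the closure of its image, with the relatively ample class
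\[\theta_U=-\Det\cF-\Det(\cF\otimes\cN')+\Det\cN+\Det(\cN\otimes\cN').\]

\textbf{Limits.} Fix an arc of $U^\circ$ and a line bundle $L$ of degree zero on the corresponding curve. Let $o_e$ be the midpoint of the edge $e$. Consider extensions $\tilde L$ of $L$ to semistable models obtained by subdividing $\Gamma$. Call $\tilde L$ \emph{balanced} if its multidegree is
\[\sum_e(c_e-o_e),\qquad\text{with $c_e$ a point of the closed edge $e$.}\]

Balanced extensions exist. Indeed, on a connected metric graph of first Betti number $b$, every divisor of degree $b$ is equivalent to one with a point on each closed edge outside some spanning tree \cite{MZ,ABKS}. Orient the tree away from the root, and let $c_e$ be the head of $e$ for each edge of the tree. It follows that every divisor of degree $b-1$ is equivalent to one of the form $\sum_ec_e-\sum_vv$. Apply this to the multidegree of any extension of $L$, plus $\sum_eo_e-\sum_vv$.

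If $\tilde L$ is balanced, the direct image of $\tilde L\otimes\cN$ on the stable model is a flat family of torsion-free sheaves with the same cohomology \cite{EP}. Its special fibre fails to be locally free exactly at the nodes for which $c_e$ is interior to $e$. Its torsion-free quotient on a subcurve has Euler characteristic equal to the number of $c_e$ at vertices of the subcurve, minus the number of those whose edge has both ends there. This is non-negative. So the sheaf is semistable, and it represents the reduction of $L\otimes\cN$ in $\overline J_U$.

Deligne's Riemann--Roch isomorphism \cite{De} gives, along the arc,
\begin{equation}\label{eq:deligne}
\theta_U=-\langle\tilde L,\tilde L\rangle-\langle\tilde L,\cO(\beta)\rangle.
\end{equation}
Over $U^\circ$ this is the canonical identification $\theta_U=-\langle L,L\rangle$.

\textbf{Gluing.} Two choices of $\cN$ differ by a line bundle of multidegree zero. So they give the same compactification $\bP_U$ of the Jacobian. The right side of \eqref{eq:deligne} does not involve $\cN$. So the two extensions of $-\langle L,L\rangle$ agree along all arcs, and hence agree, since $\bP_U$ is normal. By \'etale descent of polarized schemes we obtain $(\bP,\theta)$. The construction is canonical, so $G$ acts.

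\textbf{The divisor $E_N$.} Let $L_0=\cO(N(y-x))$, on a model where $y$ meets the smooth locus. Then $\langle L_0,L_0\rangle=-N^2\Psi$. The resulting isomorphism over $\cC^\circ$ defines a boundary divisor $E_N$ with $\sigma_N^*\theta=N^2\Psi-E_N$.

Write $\mathcal E(d)$ for the energy of the electrical flow with sources $d$. Twisting by a vertical divisor changes the self-pairing of a line bundle by the energy of the old multidegree minus that of the new one. The vertical divisor $\beta$ corresponds to minus the distance from the vertex set of $\Gamma$. So \eqref{eq:deligne} gives
\[E_N(P)=N^2R-\mathcal E\Bigl(\sum_e(c_e-o_e)\Bigr)+\sum_e\dist(c_e,o_e).\]
The electrical flow minimizes energy. So the middle energy is at most the last sum, and that sum is at most $\delta/2$. This proves \eqref{eq:theta}. If $R=0$, then $L_0$ is balanced with $c_e=o_e$, and $E_N(P)=0$.
\end{proof}

We say that an arc of $\cC^\circ$ is \emph{inner} if $y$ reduces to a smooth point of the stable curve that lies on the root.

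\begin{lemma}\label{lem:inner}
There is $\eta\in(0,1]$, independent of $N$, such that $h_{E_N}\geq\eta N^2h_\Psi$ for every inner $t$-vertical arc with $t<\tau$.
\end{lemma}

\begin{proof}
Let $D$ be the boundary divisor given by the ideal $(v,w)$ of the nodes in $\cC$. Its order at any arc is the distance from $y$ to the nearest vertex. By \eqref{eq:res} and \eqref{eq:theta}, the divisor $E_N-c_0N^2D$ is effective. It has order zero at an inner arc, so $h_{E_N}\geq c_0N^2h_D$ there.

For our arc the root is a constant curve $X$ of type $(\gamma,\nu)$, and $\nu\geq1$ because $t<\tau$. The reduction of $y$ is an $\Omega$-point of $X$, of some normalized degree $d$. Then $h_D=\nu d$ and $h_\Psi=(2\gamma+\nu)d$. So we may take $\eta=\min\{1,c_0/(2g+1)\}$.
\end{proof}

Fix a $G$-invariant ample class $A_0$ on $B$ such that $\Xi=\theta+A_0$ is ample on $\bP$.

\begin{lemma}\label{lem:slices}
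There are finitely many constructible families of subsets of $\bP$, called \emph{slices}, and a constant $M$, all independent of $N$, with the following property. Let $P$ be an arc of $\cC^\circ$ and $s$ a type with $j_{s+1}>M(j_s+NR)$.
\begin{enumerate}
\item The reduction of $\sigma_N(P)$ lies in a slice of dimension at most $\gamma_s$, whose parameter has height at most $Mh_{A_0}(P)$.
\item If $P$ is $t$-vertical with $t\leq s$, and is not inner, the slice can be taken of dimension at most $\gamma_s-\gamma_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct a balanced extension $L_0(\alpha)$, where $\alpha$ is a piecewise linear function on $\Gamma$ with integer slopes.

For $M$ large, \eqref{eq:res} shows that $y$ lies in $\Gamma_s$ or on a short initial segment of an exit. Let $\Gamma_s'$ be the union of $\Gamma_s$ and that segment. First choose $\alpha$ on $\Gamma_s'$, with $\alpha(x)=0$, so that
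\[N(y-x)+\operatorname{div}\alpha=\sum_{e\in\Gamma_s}(c_e-o_e).\]
This is possible as in the previous proof. The potential of a unit current between two points has oscillation at most their distance. Hence
\[|\alpha|\leq N\dist(x,y)+\sum_{e\in\Gamma_s}\ell_e,\]
which for $M$ large is a small fraction of the length of any exit.

Put $\alpha=0$ on the vertices outside $\Gamma_s$ and on the edges not meeting $\Gamma_s$. On the remaining part of each exit $e$, interpolate between the two end values as follows. Let $\alpha$ have slope $\pm1$ on one segment with an end at $o_e$, and be constant elsewhere. Choose the side of $o_e$ so that the resulting divisor is $c_e-o_e$. Since the exit is long, $c_e$ is interior to $e$.

The limit sheaf is therefore not locally free at any node outside $\Gamma_s$. It is a direct sum of two parts. The first is the direct image of $\cN$ from the normalized components outside $\Gamma_s$. The second is the direct image of a line bundle on a partial normalization of the curve of arithmetic genus $\gamma_s$ defined by $\Gamma_s$.

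The partial normalization and the multidegree are determined by which $c_e$ lie at which vertices. Fix this finite amount of data, together with the subgraph $\Gamma_s$ and the point of the chart $U$. The possible sheaves then form a family of dimension at most $\gamma_s$. The corresponding subsets of $\bP$ are the slices of the first kind. Their parameter spaces are quasi-finite over $B$, so (H) gives the bound on the height in (1).

For slices of the second kind, we also fix the line bundle $\cN\otimes\mathcal G$ induced on the root $X$. This lowers the bound on the dimension by the genus of $X$. The degree of $\mathcal G$ is bounded, being the number of $c_e$ at the root. So these slices again form finitely many families. Their parameter spaces are quasi-finite over the product of $B$ with a moduli space of pointed curves equipped with a line bundle.

In the situation of (2), $\mathcal G=\cO_X(-Nx+\sum n_pp)$, where $p$ runs over the points of $X$ lying over nodes and the $n_p$ are slopes of $\alpha$. The root and these points are constant, so $(X,\mathcal G)$ is constant. The bound on the height follows again from (H).
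\end{proof}

\section{Adding a point to the curve}\label{sec:step}

Fix an integer $a\geq3g-2$. The induction needs hypersurfaces that move in complete families.

Suppose given $G$-invariant morphisms $\Phi_i\colon Y_n^\circ\to|\cO_{\PP^r}(d_i)|$ for $1\leq i\leq a$, where $r\geq1$. Put
\[\cH_i=\{(P,\lambda)\in Y_n^\circ\times\PP^r:\lambda\in\Phi_i(P)\},\]
\[W_{>i}=\{(P,\lambda_{i+1},\dots,\lambda_a):(P,\lambda_l)\in\cH_l\text{ for all }l>i\}.\]
We write $\Lambda$ for the relevant product of copies of $\PP^r$.

\begin{definition}
The $\Phi_i$ form an \emph{$n$-system of rank $r$} if the following hold.
\begin{enumerate}
\item[(S1)] The complement of each $\cH_i$ is affine.
\item[(S2)] $W_{>0}$ is positive.
\item[(S3)] $W_{>\gamma_s}$ is $s$-positive for every $s<\tau$.
\item[(S4)] $W_{>a-n}$ is finite over $B^\circ\times\Lambda$, and $W_{>a-n-1}$ is finite over $M_g\times\Lambda$.
\end{enumerate}
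\end{definition}

\begin{lemma}\label{lem:start}
There are $0$-systems of every rank.
\end{lemma}

\begin{proof}
Pull back $a$ general hypersurfaces of large degree from $\overline M_{g,1}\times\PP^r$. Apply Lemma~\ref{lem:general} to one hypersurface at a time, with $\Sigma$ a single hyperplane. We find that none of them contains a set $\{b\}\times\PP^r$, so they define morphisms $\Phi_i$. We also find that (S4) holds. Condition (S1) holds because $\delta$ is a Cartier divisor.

We have $a\geq\dim B$, and by Lemma~\ref{lem:keel} the fibres of $S_s\to V_s$ have dimension at most $a-\gamma_s$. So, for all values of the parameters, the $a$ hypersurfaces meet in a finite subset of $B$, and the last $a-\gamma_s$ of them meet each fibre of $S_s\to V_s$ in a finite set. The arcs that occur in (S2) and (S3) therefore have constant reduction, and $D=\delta$ works.
\end{proof}

\begin{proposition}\label{prop:step}
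Let $n\leq a-g$. If there are $n$-systems of every rank, then there are $(n+1)$-systems of every rank.
\end{proposition}

\begin{proof}
\textbf{Step 1: the new hypersurfaces.}
Fix $r\geq1$. Put $Q=(\bP/G)\times\PP^r$ and $r'=\dim Q$. Embed $Q$ by the sum of a multiple of $\Xi$ and $\cO_{\PP^r}(1)$. Let $(\Phi_i)$ be an $n$-system of rank $r'$. We denote its parameters by $\mu_i\in\PP^{r'}$.

For $k$ prime to the characteristic, let $[k]\colon\PP^{r'}\to\PP^{r'}$ raise the coordinates to the $k$-th power. Let $\Phi_i^k(P)$ be the direct image of the divisor $\Phi_i(P)$ under $[k]$, and let $\Sigma_i^k$ be the closure of the image of $\Phi_i^k$. Given $N\geq1$, exponents $k_1\leq\dots\leq k_a$ and finite morphisms $\vartheta_i\colon Q\to\PP^{r'}$, put
\[\cH_i'=\{(P,y,\lambda)\in Y_{n+1}^\circ\times\PP^r:\vartheta_i(\sigma_N(y),\lambda)\in\Phi_i^{k_i}(P)\}.\]
Write $W'_{>i}$ for the corresponding intersections.

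The image of $\cH_i$ under $[k_i]$ has affine complement. Indeed, the preimage of that complement is an intersection of translates of the complement of $\cH_i$ under the Galois group of $[k_i]$. The set $\cH'_i$ is the preimage of this image under a finite morphism. So (S1) holds for the $\cH_i'$.

Choose the $\vartheta_i$ very general, of sufficiently large degree. We claim that the following then hold for all $N$ and all $k_i$.
\begin{enumerate}
\item[(G1)] No $\{z\}\times\PP^r$ is mapped by $\vartheta_i$ into a member of $\Sigma_i^{k_i}$. Hence $\cH_i'$ is defined by a $G$-invariant morphism $\Phi_i'$.
\item[(G2)] Let $0\leq\gamma\leq\gamma'\leq g$. For any $\lambda_i\in\PP^r$ and $\phi_i\in\Sigma_i^{k_i}$, a slice of dimension at most $\gamma'-\gamma$ contains only finitely many $z$ with $\vartheta_i(z,\lambda_i)\in\phi_i$ for all $\gamma<i\leq\gamma'$.
\item[(G3)] The $\cH_i'$ satisfy (S4) for $n+1$.
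\end{enumerate}
In each case we apply Lemma~\ref{lem:general} to one $\vartheta_i$ at a time, and to the components of positive dimension left by the conditions already imposed. The numbers of parameters are bounded independently of $N$ and the $k_i$, because $\dim\Sigma_i^k\leq\dim Y_n$. There are only countably many choices of $N$ and the $k_i$. This proves (G1) and (G2).

For (G3), the old condition (S4) shows that each fibre of $W'_{>a-n}$ over $B^\circ\times\Lambda$ is finite over the curve of points $y$. So it has dimension at most one and maps finitely to $\bP$. The hypersurface $\cH'_{a-n}$ therefore makes these fibres finite. The fibres of $W'_{>a-n-1}$ over $M_g\times\Lambda$ then have dimension at most one and map finitely to $B$, hence to $\bP$. The hypersurface $\cH'_{a-n-1}$ makes them finite as well.

It remains to choose the $k_i$ and $N$ so that (S2) and (S3) hold.

\medskip
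\textbf{Step 2: what the old system gives.}
Choose an ample class $A_n$ on $Y_n$ with $A_n-A_0$ nef, and put
\[h(P)=h_{A_n}(P)+\sum_ih(\Phi_i(P)).\]
This is the height of a nef class on a model of $Y_n^\circ$, and $h\geq h_{A_0}$.

The set $W_{>\gamma_s}$ is $s$-positive for every $s\leq\tau$. For $s<\tau$ this is (S3). For $s=\tau$ it follows from (S4) and the hypothesis $g\leq a-n$, since $\tau$-vertical arcs then have constant reduction. Apply Proposition~\ref{prop:extend} to these sets and to $W_{>0}$. We obtain boundary divisors $T_s$, $T_*$ and $F_s$, and constants $C\geq1$, $m$ and $M$, with
\begin{equation}\label{eq:orders}
\delta-Cj_s\leq T_s\leq C\delta,\qquad\delta\leq T_*\leq C\delta,\qquad j_s\leq F_s\leq Cj_s.
\end{equation}
None of these depends on $N$ or the $k_i$. Enlarge $M$ so that it also serves in Lemma~\ref{lem:slices}.

We treat (S2) and (S3) together. Let $t$ be either a type less than $\tau$ or the symbol $*$. Put $\gamma_*=0$, regard $*$ as smaller than every type, and let \emph{$*$-vertical} mean vertical. Pass to a normal finite cover $W''$ of $W'_{>\gamma_t}$ on which, for $i>\gamma_t$, there are points $\mu_i$ with
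\[[k_i]\mu_i=\vartheta_i(\sigma_N(y),\lambda_i),\qquad(P,\mu_i)\in\cH_i.\]
We also arrange that $W''$ maps to the covers that carry the $T_s$ with $s\geq t$. Then these $T_s$, the $F_s$ and $E_N$ pull back to $W''$.

From now on we consider $t$-vertical arcs of $W''$, and write $h_\Xi$ for the height of $\sigma_N(y)$. As $\lambda_i$ has constant reduction, the height of $\mu_i$ is a fixed multiple of $h_\Xi/k_i$. So there is a constant $c$, independent of $N$ and the $k_i$, such that with $\varepsilon_s=c/k_{\gamma_s+1}$ we have
\begin{equation}\label{eq:old}
h_{T_s}\geq h-\varepsilon_sh_\Xi-m\,h_\psi,\qquad h_{F_s}\leq m\,h_\psi\qquad\text{if }j_{s+1}>Mj_s.
\end{equation}
Here $s\geq t$ is a type. If $t=*$ we also have, for all vertical arcs,
\begin{equation}\label{eq:oldstar}
h_{T_*}\geq h-\varepsilon_*h_\Xi.
\end{equation}

\medskip
\textbf{Step 3: the main estimate.}
Let $s\geq t$ be a type. Say that an arc is \emph{adapted to $s$} if
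\[j_{s+1}>M(j_s+NR).\]
Consider such an arc, and suppose that $t=*$ or that the arc is not inner. By Lemma~\ref{lem:slices}, the reduction of $\sigma_N(y)$ lies in a slice of dimension at most $\gamma_s-\gamma_t$. It also satisfies the equations with indices $\gamma_t<i\leq\gamma_s$, where $\phi_i$ is the reduction of $\Phi_i^{k_i}(P)$. The height of $\phi_i$ is a multiple of $h(\Phi_i(P))$, by a factor depending on $k_i$. So (G2) and (H) give
\begin{equation}\label{eq:cut}
h_\Xi\leq C_{\gamma_s}\,h.
\end{equation}
The constant $C_\gamma\geq1$ depends on $k_1,\dots,k_\gamma$, but not on $N$ or on the later exponents.

We can therefore choose $k_1,k_2,\dots,k_{g+1}$ in turn so that
\[\varepsilon_*\leq\tfrac12,\qquad(1+2/\eta)\,\varepsilon_s\,C_{\gamma_s}\leq\tfrac12\quad\text{for every type }s.\]
Put $k_i=k_{g+1}$ for $i>g+1$, and put $b_s=2\varepsilon_s/\eta$. Then $\varepsilon_s\leq b_s\leq\frac12$.

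We claim that every $t$-vertical arc adapted to $s$ satisfies
\begin{equation}\label{eq:main}
h_{T_s+b_sE_N}\geq\tfrac12h+\varepsilon_sN^2h_\Psi-m\,h_\psi.
\end{equation}
In the case just considered, \eqref{eq:theta} gives $h_{E_N}\geq N^2h_\Psi-h_\Xi$, and the claim follows from \eqref{eq:old} and \eqref{eq:cut}.

In the remaining case $t$ is a type and the arc is inner. Lemma~\ref{lem:inner} gives $b_sh_{E_N}\geq2\varepsilon_sN^2h_\Psi\geq0$. Then \eqref{eq:theta} gives $h_\Xi\leq N^2h_\Psi+h$. The claim now follows from \eqref{eq:old}.

\medskip
\textbf{Step 4: selecting a type.}
Choose numbers $\rho_s>0$ with $\rho_{s+1}b_{s+1}\geq2(C+1)\rho_s$. For numbers $\kappa_s>0$ to be determined, put
\[U_s=\rho_s\,(T_s+b_sE_N-\kappa_sF_s),\qquad q=\delta+N^2R.\]
By \eqref{eq:theta} and \eqref{eq:orders},
\begin{equation}\label{eq:U}
\rho_s\bigl(b_sq-C(1+\kappa_s)j_s\bigr)\leq U_s\leq\rho_s\bigl((C+1)q-\kappa_sj_s\bigr).
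\end{equation}

For a $t$-vertical arc, let $s$ be the largest of the types $s\geq t$ at which $U_s$ is maximal. We show that the arc is adapted to $s$, if the $\kappa_s$ and $N$ are well chosen. This is clear if $s=\tau$, so suppose that $s<\tau$.

The smallest type under consideration is $t$ or $0$, and its function $j$ vanishes at our arc. So the maximum is non-negative, and \eqref{eq:U} gives $\kappa_sj_s\leq(C+1)q$. Hence
\[j_s+NR\leq\Bigl(\frac{C+1}{\kappa_s}+\frac1N\Bigr)q.\]
On the other hand $U_{s+1}<U_s$, so \eqref{eq:U} also gives
\[\rho_{s+1}C(1+\kappa_{s+1})\,j_{s+1}>\bigl(\rho_{s+1}b_{s+1}-(C+1)\rho_s\bigr)q\geq\rho_sq.\]
The second bound does not involve $\kappa_s$. Choose $\kappa_\tau=1$, and then $\kappa_{\tau-1},\dots,\kappa_0$ in turn, each large in terms of the previous one. For all large $N$, the two bounds then give $j_{s+1}>M(j_s+NR)$, as required.

Put $m'=\max_s\rho_s(1+\kappa_s)m$. Fix $N$ as above, and so large that $\rho_s\varepsilon_sN^2>m'$ for all $s$. By \eqref{eq:old} and \eqref{eq:main}, the selected type satisfies
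\begin{equation}\label{eq:final}
h_{U_s}\geq\tfrac12\rho_sh+\rho_s\varepsilon_sN^2h_\Psi-m'h_\psi.
\end{equation}
The class $\Psi$ is nef and relatively ample. So $h+h_\Psi$ is at least a positive multiple of the height of an ample class on $Y_{n+1}$.

\medskip
\textbf{Step 5: proof of (S3).}
Let $t<\tau$ be a type, and put
\[D=\max(\rho_tb_t\delta,\ U_t,\dots,U_\tau).\]
For a $t$-vertical arc we have $U_t\geq\rho_tb_t\delta$. So the maximum is attained by the selected $U_s$. Moreover $h_\psi=0$. By \eqref{eq:max} and \eqref{eq:final}, $h_D$ is at least a fixed positive multiple of $h+h_\Psi$. Thus $W'_{>\gamma_t}$ is $t$-positive.

\medskip
\textbf{Step 6: proof of (S2).}
Let $t=*$, let $\rho_*=\rho_0b_0/C$, and put
\[D=\max(\rho_*T_*,\ U_0-m'\Delta,\dots,U_\tau-m'\Delta),\]
where $\Delta$ is the divisor $y=x$. This is a boundary divisor, and $D\geq\rho_*\delta$.

Suppose first that, at a vertical arc, the maximum is attained by $U_s-m'\Delta$ for the selected $s$. Since $h_\psi+h_\Delta\leq h_\Psi$, inequalities \eqref{eq:max} and \eqref{eq:final} give
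\[h_D\geq\tfrac12\rho_sh+(\rho_s\varepsilon_sN^2-m')h_\Psi.\]

Otherwise the maximum is attained only by $\rho_*T_*$. As $U_0\geq\rho_0b_0\delta\geq\rho_*T_*$, the order of $\Delta$ is positive. So $y$ reduces into $\Delta$, and $h_\Psi=0$ and $R=0$. The effective divisor $E_N$ then has order zero, so $h_{E_N}\geq0$. By \eqref{eq:theta} we get $h_\Xi\leq h_{A_0}\leq h$. Now \eqref{eq:max} and \eqref{eq:oldstar} give $h_D\geq\frac12\rho_*h$.

In both cases $h_D$ is at least a fixed positive multiple of $h+h_\Psi$. Thus $W'_{>0}$ is positive.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Fibre powers}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Since $n\geq2g$, the number $a=g-2+n$ is at least $3g-2$. By Lemma~\ref{lem:start} and Proposition~\ref{prop:step}, there is an $(n-1)$-system, because $n-1=a-g+1$.

Fix parameters $\lambda_1,\dots,\lambda_a\in\PP^r(\Bbbk)$. The sets $\{P:\lambda_i\in\Phi_i(P)\}$ are closed and $G$-invariant in $Y_{n-1}^\circ$. So they are the preimages of closed subsets $H_i\subset C_g^n$. Their complements are affine by (S1), and their intersection is affine by (S2) and Lemma~\ref{lem:ample}. Chevalley's theorem transfers both facts to $C_g^n$, which proves (1). Statement (2) is (S4). Finally, the sets $H_1\cap\dots\cap H_i$ for $0\leq i\leq a$ form an affine flag of length $a$.
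\end{proof}

\subsection{Finite covers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n=2g$ and let $X=H_{g-1}\cap\dots\cap H_a$. This is an intersection of $n$ sets with affine complements. It meets every fibre of $C_g^n\to M_g$, because a projective variety of dimension $n$ is not covered by $n$ affine open subsets. So $X\to M_g$ is finite and surjective. The sets $X\cap H_1\cap\dots\cap H_i$ for $0\leq i\leq g-2$ form an affine flag of length $g-2$. Let $M'$ be the normalization of a component of $X$ that dominates $M_g$. Affine flags pull back along affine morphisms, so $\asn M'\leq g-2$.

In the same way, $H_g\cap\dots\cap H_a$ gives a finite cover of $M_{g,1}$ with an affine flag of length $g-1$. Pull it back along the affine morphism $M_{g,m}\to M_{g,1}$, and normalize a dominant component.
\end{proof}

\subsection{Cohomology}

\begin{proof}[Proof of Corollary~\ref{cor}]
We first recall why an affine flag of length $q$ on a variety $X$ gives the two bounds, with $q$ in place of $g-2$; compare \cite{RV}. The inclusion of the affine open set $X\setminus X_1$ is an affine morphism. If $\cF$ is quasi-coherent, its local cohomology sheaves along $X_1$ therefore vanish in degrees greater than one. If $\cF$ is constructible, with support of dimension $d$, Artin's vanishing theorem shows that the $b$-th local cohomology sheaf has support of dimension at most $d+1-b$. In both cases the bound follows from the affine case and induction on $q$.

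Now let $f\colon M'\to M$ be one of the covers in Theorem~\ref{thm:main}, with its flag of length $q$. Coherent cohomological dimension is invariant under finite surjective morphisms \cite[\S1]{Hart}. This proves (1).

For (2), argue by induction on $d=\dim\supp\cF$, and for fixed $d$ by descending induction on $i>d+q$. Let $j$ be the inclusion of a dense open subset of the support over which $f$, with reduced structures, is \'etale up to a radicial morphism. The trace
\[f_*f^*j_!j^*\cF\longrightarrow j_!j^*\cF\]
is surjective. Its source has no cohomology in degree $i$, and by the descending induction its kernel has none in degree $i+1$. So $H^i(M,j_!j^*\cF)=0$. The quotient $\cF/j_!j^*\cF$ has support of smaller dimension, and the result follows.
\end{proof}

\section{Remaining questions}\label{sec:questions}

\begin{remark}
Over $\mathbb C$, Artin's theorem holds for sheaves that are locally constant along an algebraic stratification, with arbitrary stalks \cite{No}. Hence so does Corollary~\ref{cor}(2), by the same proof. The Bredon cohomology of $\Mod_g$ for the family of finite subgroups is the cohomology of $M_g$ with coefficients in such a sheaf. So we recover the upper bound $4g-5$ of \cite{Har,AMP} for the proper cohomological dimension, without the curve complex and without a study of the finite subgroups.
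\end{remark}

Our flags do not descend to $M_g$. The image of one stratum can meet the image of the next along an additional subset of codimension greater than one, and removing that subset destroys affineness. The case $n=0$ of the next question is Looijenga's stratification conjecture.

\begin{question}
Is $\asn C_g^n=g-2+n$ for $0\leq n<2g$?
\end{question}

In the cover $M'$, the complement of the last stratum is a union of $g-2$ affine open subsets. The last stratum is affine, but we have no reason to expect that it lies in an affine open subset.

\begin{question}
Is some finite cover of $M_g$ a union of $g-1$ affine open subsets?
\end{question}

\end{document}
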